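\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
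\DeclareMathOperator{\Imag}{Im}

\title[Monodromy of Lagrangian fibrations]%
{Arithmeticity of the monodromy of Lagrangian fibrations and Lagrangian families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the monodromy group of a Lagrangian fibration of an irreducible
holomorphic symplectic manifold is commensurable with a product of integral
symplectic groups. The proof allows the $2$-form to degenerate, and gives the
same result for complete families of Lagrangian submanifolds and for Severi
varieties of K3 surfaces.
\end{abstract}

\maketitle

\section{Introduction}

Let $f\colon X\to\hat B$ be a surjective morphism with connected fibers from a
compact K\"ahler manifold to a projective variety, and let $B\subseteq\hat B$ be
a smooth dense Zariski open subset over which $f$ is smooth. We assume that the
variation of Hodge structure $V=R^1f_*\Z|_B$ has a rational polarization, as it
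does when $X$ is projective. Its \emph{monodromy group} $\Gamma$ is the image of
$\pi_1(B,b)$ in $\Sp(H^1(X_b,\Z))$. A holomorphic $2$-form $\sigma$ on $X$ that
vanishes on the smooth fibers induces, by contraction, a linear map
\begin{equation}\label{eq:phi}
  \phi\colon T_bB\to H^0(X_b,\Omega^1_{X_b}).
\end{equation}
For a Lagrangian fibration, $\phi$ is an isomorphism. We show that the
surjectivity of $\phi$ forces $\Gamma$ to be arithmetic.

\begin{thm}\label{main}
Suppose that \eqref{eq:phi} is surjective for general $b\in B$. Then there is an
orthogonal decomposition of Hodge structures
$H^1(X_b,\Q)=V_0\oplus V_1\oplus\dots\oplus V_l$ such that $\Gamma$ is
commensurable with
\[
  \{1\}\times\Sp(V_{1,\Z})\times\dots\times\Sp(V_{l,\Z}),
  \qquad V_{i,\Z}=V_i\cap H^1(X_b,\Z).
\]
\end{thm}

\begin{cor}\label{cor:HK}
Let $f$ be a Lagrangian fibration of an irreducible holomorphic symplectic
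manifold of dimension $2n$ over a normal projective base. Either $f$ is
isotrivial and $\Gamma$ is finite, or $\Gamma$ is commensurable with
$\Sp_{2p}(\Z)^l$ for some factorization $n=pl$. If $f$ is not isotrivial and has
a simple smooth fiber, then $\Gamma$ has finite index in $\Sp(H^1(X_b,\Z))$.
\end{cor}

\begin{cor}\label{cor:families}
The conclusion of Theorem~\ref{main} holds for the first cohomology of
\begin{enumerate}
\item the fibers of a Lagrangian fibration by abelian varieties on a projective
variety with symplectic singularities;
\item the members of the complete family of smooth deformations of a connected
Lagrangian submanifold in a projective holomorphic symplectic manifold;
\item the normalizations of the members of an irreducible $g$-dimensional family
of distinct integral curves of geometric genus $g$ on a projective K3 or abelian
surface. This includes every component of a Severi variety of integral nodal
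curves on a K3 surface.
\end{enumerate}
\end{cor}

Griffiths and Schmid \cite{GS} asked whether monodromy groups in algebraic
geometry are always arithmetic. They are not, even for families of abelian
varieties \cite{DeligneMostow,Nori}, and deciding between arithmetic and thin
monodromy for a given class of families is usually hard \cite{Sarnak}. For
particular Lagrangian fibrations one can use the theory of vanishing lattices
\cite{Janssen}, but this requires knowing the singular fibers. The general
results that we know of concern only the Zariski closure of $\Gamma$. In the
situation of Corollary~\ref{cor:HK}, Voisin \cite{Voisin:torsion} proved that
$V\otimes\R$ is an irreducible variation, and Bakker \cite{Bakker} that the period
map is constant or generically finite. Varvak \cite{Varvak1,Varvak2} showed that
in the second case the identity component of the Zariski closure is a power of a
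symplectic group, also for primitive symplectic varieties.

We rely on two theorems from outside the subject. One is the Ax--Schanuel theorem
of Mok, Pila, and Tsimerman \cite[Thm.~1.1]{MPT}.

\begin{thm}[Mok--Pila--Tsimerman]\label{thm:AS}
Let $q\colon D\to S$ be the uniformization of a connected Shimura variety, with
compact dual $\check D$. Let $\Lambda\subseteq D$ be a connected locally closed
complex submanifold such that $q(\Lambda)$ lies in no proper weakly special
subvariety. If $Z\subseteq\check D$ and $Y\subseteq S$ are algebraic subvarieties
containing $\Lambda$ and $q(\Lambda)$, then
$\dim Y+\dim Z\geq\dim\Lambda+\dim S$.
\end{thm}

The other is the arithmeticity criterion of Singh and Venkataramana
\cite[Thm.~1.2]{SV}, in the form given in \cite[Prop.~4.1]{MS} and
\cite[Lem.~1]{BDN}. A \emph{transvection} with direction $a\neq0$ is a map
$x\mapsto x+n\langle x,a\rangle a$ with $n\neq0$.

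\begin{thm}[Singh--Venkataramana]\label{thm:SV}
A Zariski dense subgroup of $\Sp_{2g}(\Z)$ has finite index if it contains two
transvections whose directions are orthogonal and linearly independent.
\end{thm}

The main difficulty is to find a single transvection in $\Gamma$, because we
know nothing about the singular fibers. After some reductions, $\phi$ identifies
the tangent bundle of $B$ with the Hodge bundle. A normalized frame of the Hodge
bundle then becomes a system of commuting vector fields $\partial_i$, for which
the derivatives $\partial_k\tau_{ij}$ of the period matrix are totally symmetric.
We pass to the most singular part of these vector fields along a deepest stratum
of the boundary, where the same identities hold. Compactness of the stratum
implies that the limiting vector fields move only the toric part of the
degeneration, and the extension of $\sigma$ to $X$ implies that they then span a
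rational line in the space of monodromy logarithms. By symmetry, this line
consists of operators of rank one. A congruence argument produces the second
transvection.

\begin{remark}
At a general point of the discriminant of a Lagrangian fibration on a symplectic
manifold, the monodromy logarithm has rank at most one. Bakker and Schnell
\cite[\S3]{BS} obtain this by writing the Lie bracket in a frame of the canonical
extension, and it is a key step in \cite{Varvak2}. Their argument needs $\phi$ to
extend to an \emph{isomorphism} in codimension one, which fails in the generality
of Theorem~\ref{main}. We also work with the bracket in the canonical extension,
but along a stratum of arbitrary codimension. The transvection that we find is a
product of local monodromies, possibly with exponents of both signs.
\end{remark}

\subsection*{Outline}
Section~\ref{sec:special} translates the hypothesis into Hodge theory, and
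Section~\ref{sec:closure} describes the Zariski closure of $\Gamma$.
Section~\ref{sec:compact} shows that the symmetry of $\partial_k\tau_{ij}$ cannot
occur in a nondegenerate way inside a compact family of abelian varieties. The
limiting vector fields are constructed in Section~\ref{sec:boundary} and the
transvection in Section~\ref{sec:transvection}. Section~\ref{sec:proof} contains
the proofs of Theorem~\ref{main} and its corollaries.

\subsection*{Notation and terminology}
A \emph{variation} is a polarized integral variation of Hodge structure of type
$(1,0)+(0,1)$ on a smooth connected quasi-projective variety. We write $F$ for
the Hodge bundle of type $(1,0)$, $\nabla$ for the connection, and
$\theta\colon T_B\to\Sym^2F^\vee$ for the differential of the period map. The
symbol $\cA_g$ denotes the moduli space of principally polarized abelian
varieties with level $3$ structure, and $\HH_g$ its universal cover. A variation
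is \emph{normalized} if it is pulled back from $\cA_g$. This can always be
arranged by passing to a finite \'etale cover and a commensurable lattice, which
does not change the commensurability class of the monodromy group.

A \emph{good compactification} is a smooth projective one with simple normal
crossing boundary. If the local monodromy is unipotent, as it is for normalized
variations, then $F$ has a canonical extension $\bar F$, compatible with
pullbacks and direct sums. The \emph{contractions} of a symmetric trilinear form
$C$ are the bilinear forms $C(a,-,-)$, and its \emph{kernel} is the space of all
$a$ with $C(a,-,-)=0$.

\section{The tangent bundle as a Hodge bundle}\label{sec:special}

We begin by isolating the properties of $\phi$ that the proof uses. Let $V$ be a
variation on $B$. We call $\phi\in H^0(B,\Omega^1_B\otimes F)$ \emph{admissible}
if $\nabla\phi=0$ and the following holds: for every morphism $B'\to B$ from a
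smooth variety, and every good compactification $\bar B'$ with unipotent local
monodromy, the pullback of $\phi$ extends to a section of
$\Omega^1_{\bar B'}\otimes\bar F$. Logarithmic poles are not allowed.
Admissibility is preserved by pullback and by projection to a direct summand of
$V_\Q$.

\begin{lemma}\label{lem:admissible}
The form $\phi$ in \eqref{eq:phi} is admissible.
\end{lemma}

\begin{proof}
Pairing $\phi$ with a locally constant family of loops in the fibers gives, up
to sign, the integral of $\sigma$ along these loops. This $1$-form is closed
because $\sigma$ is closed, and so $\nabla\phi=0$.

Given $B'\to B$, let $X'$ be the closure of $X\times_BB'$ in $X\times\bar B'$, a
compact analytic set. Let $\kappa$ be a K\"ahler form on $X$, and let $d$ be the
dimension of the fibers. The metric
$\|\alpha\|^2=i\int\alpha\wedge\bar\alpha\wedge\kappa^{d-1}$ on $F$ comes from a
real polarization. It is uniformly comparable to the Hodge metric, since two
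polarizations differ by a flat automorphism of the variation. In coordinates
$x_1,x_2,\dots$ on a small polydisk in $\bar B'$, the integral of
$\|\phi(\partial/\partial x_j)\|^2$ is a constant multiple of the integral of the
smooth form
\[
  \sigma\wedge\bar\sigma\wedge\kappa^{d-1}\wedge
  \prod_{j'\neq j}i\,dx_{j'}\wedge d\bar x_{j'}
\]
over the preimage of the polydisk in $X'$. It is therefore finite. In weight
one, the Gram matrix of a local frame of $\bar F$ is bounded below near the
boundary, as one sees from the imaginary part of the period matrix. The
coefficients of $\phi$ in such a frame are thus square integrable, and extend
holomorphically.
\end{proof}

A \emph{special variation} is a variation together with an admissible form
$\phi$ that is an isomorphism $T_B\to F$. Let $2g$ be its rank, so that
$\dim B=g$. A local symplectic basis $\alpha_i,\beta_i$ of $V_\Q$ determines a
period matrix $\tau$ with values in $\HH_g$, and a frame
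$e_i=\beta_i+\sum_j\tau_{ij}\alpha_j$ of $F$. The equation $\nabla\phi=0$ says
that
\begin{equation}\label{eq:u}
  \phi=\sum_i du_i\otimes e_i
  \qquad\text{and}\qquad \sum_i d\tau_{ij}\wedge du_i=0
\end{equation}
for local coordinates $u_1,\dots,u_g$. Put $\partial_i=\partial/\partial u_i$.
For $a,b,c\in\C^g$, write $\partial_a=\sum a_i\partial_i$ and
$\tau(b,c)=b^t\tau c$. Then
\begin{equation}\label{eq:cubic}
  [\partial_a,\partial_b]=0,\qquad
  \partial_a\tau(b,c)\ \text{is symmetric in } a,b,c.
\end{equation}
In particular, the image of $\theta$ is the space of contractions of a section
of $\Sym^3F^\vee$. These identities are the cubic condition of Donagi and Markman
\cite{DM} and the special K\"ahler condition of Freed \cite{Freed}; see also
\cite[Lem.~3.1]{BS}.

\section{The Zariski closure of the monodromy group}\label{sec:closure}

For a variation $V$, let $G$ be the identity component of the Zariski closure of
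the monodromy group, and let $\fg=\Lie G_\C$. By the theorems of Deligne and
Andr\'e \cite{Andre}, $G$ is semisimple, and normal in the Mumford--Tate group at
a Hodge generic point. At every point, the Hodge decomposition induces a grading
$\fs=\fs^{-1}\oplus\fs^0\oplus\fs^1$ of each simple ideal $\fs\subseteq\fg$, and
$\theta$ takes values in $\fg^{-1}\subseteq\Sym^2F^\vee$. The subspace
$V_\fs=\fs V_\C$ is symplectic and compatible with the Hodge decomposition, so
$F_\fs=F\cap V_\fs$ is Lagrangian in it.

We call a $\Q$-simple factor $H$ of $G$ \emph{symplectic} if
$\fs=\mathfrak{sp}(V_\fs)$ for one simple ideal $\fs$ of $\Lie H_\C$. By Galois
conjugation, this then holds for all of them, and the $V_\fs$ have a common
dimension $2p$. By Schur's lemma, the other simple ideals of $\fg$ annihilate
$V_\fs$. Hence the $V_\fs$ are mutually orthogonal, and each is defined over $\R$
because the Hodge form on $F_\fs$ is definite. Their sum is the complexification
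of a rational Hodge substructure $V_H$, and $H_\C=\prod\Sp(V_\fs)$ is a direct
factor of $G_\C$.

The following lemma is in the spirit of the classical theory of prolongations of
linear Lie algebras.

\begin{lemma}\label{lem:prolongation}
Fix a point of the base, and let $C\in\Sym^3F^\vee$ have all its contractions in
$\fg^{-1}$. Then $C=\sum C_\fs$ with $C_\fs\in\Sym^3F_\fs^\vee$, where $\fs$ runs
over the simple ideals that belong to symplectic factors.
\end{lemma}

\begin{proof}
Identify $\mathfrak{sp}(V_\C)$ with $\Sym^2V_\C$, and $F^\vee$ with $V^{0,1}$.
The product of two operators of degree $-1$ is zero. Thus two distinct ideals
with $\fs^{-1}\neq0$ cannot both act nontrivially on an irreducible submodule,
and the corresponding subspaces $V_\fs$ form a direct sum. Since
$\fs^{-1}\subseteq\Sym^2V_\fs^{0,1}$, the cubic has no mixed terms. We get
$C=\sum C_\fs$, where $C_\fs$ belongs to the $\fs^0$-module $P_\fs$ of elements
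of $\Sym^3V_\fs^{0,1}$ with all contractions in $\fs^{-1}$. We have to show that
$P_\fs\neq0$ implies $\fs=\mathfrak{sp}(V_\fs)$.

The contractions of elements of $P_\fs$ span a nonzero subspace of $\fs^{-1}$
that is stable under the parabolic subalgebra $\fs^0\oplus\fs^{-1}$. It therefore
contains a highest root vector $x$. Complete $x$ to an $\mathfrak{sl}_2$-triple
$(x,z,y)$ with $z\in\fs^0$ and $y\in\fs^1$. The weight $2$ space of $z$ in $\fs$
is $\C x$. As $x^2=0$, the weight spaces of $z$ in $V_\fs$ are $U_{-1}$, $U_0$,
$U_1$, where $U_1=xV_\fs\subseteq V^{0,1}$ and $U_{-1}=yV_\fs\subseteq V^{1,0}$.
Moreover, $x$ is a nondegenerate element of $\Sym^2U_1$. Only the weights $0$ and
$1$ occur in $V_\fs^{0,1}$, so $P_\fs$ contains a nonzero element $C'$ of weight
$2$ or $3$.

If the weight is $3$, all contractions of $C'$ are multiples of $x$. Then $C'$ is
a cube and $x$ has rank one. If the weight is $2$, then $C'=x\ell$ with
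$0\neq\ell\in U_0$, and its contractions show that $\ell U_1\subseteq\fs$. Then
$\fs$ also contains $[y,\ell U_1]=\ell U_{-1}$ and
$[\ell U_1,\ell U_{-1}]=\C\ell^2$.

In both cases $\fs$ contains an operator of rank one, and is spanned by its
conjugates. This operator is nonzero on each irreducible summand of $V_\fs$, so
$V_\fs$ is irreducible. An irreducible subalgebra of a symplectic Lie algebra
that is generated by operators of rank one is the whole algebra
\cite[Lem.~5.11]{Deligne}.
\end{proof}

We say that a normalized variation is of \emph{Hilbert--Siegel type} if the
Zariski closure of its monodromy group is a connected $\Q$-simple group $G$ that
is symplectic and satisfies $V_G=V_\Q$. The last part of the next proof adapts
Bakker's argument for maximal variation \cite{Bakker}.

\begin{prop}\label{prop:decomposition}
After a finite \'etale base change, a special variation has an orthogonal
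decomposition $V_\Q=V_0\oplus V_1\oplus\dots\oplus V_l$ with the following
properties.
\begin{enumerate}
\item $V_0$ is constant, and for $i\geq1$ the summand $V_i$ is of Hilbert--Siegel
type for a suitable lattice. If $G_i$ is its group, then
$G=G_1\times\dots\times G_l$.
\item For $i\geq1$, the components of $\theta$ and $\phi$ satisfy
$\ker\theta_i=\ker\phi_i$ at a general point.
\end{enumerate}
In particular, a special variation of Hilbert--Siegel type has a generically
finite period map.
\end{prop}

\begin{proof}
We may assume that the monodromy group lies in $G$. By \eqref{eq:cubic} and
Lemma~\ref{lem:prolongation}, $\theta$ takes values in the symplectic factors. If
$H$ were any other $\Q$-simple factor, the integral variation of Hodge structure
$\Lie H$ would have zero Higgs field, hence finite monodromy, which is absurd.
This gives (1), after a further cover. The decomposition of the cubic also shows
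that $\ker\phi_i\subseteq\ker\theta_i$.

For the opposite inclusion, choose a good compactification $\bar B$ on which the
period map of $V_i$ extends to a morphism to a compactified moduli space. Its
Stein factorization restricts to a smooth projective morphism $\pi\colon B'\to S$
with connected fibers, where $B'\subseteq\bar B$ is dense and open and $V_i$ is
the pullback of a variation $W$ on $S$ with the same monodromy group. The form
$\phi_i$ is closed and holomorphic on $B'$. Integrating it over loops in the
fibers gives a morphism of local systems $(R^1\pi_*\C)^\vee\to W_\C$ whose image
lies in the Hodge bundle, and so is isotropic. But every nonzero local subsystem
of $W_\C$ contains some $V_\fs$. Hence all these periods are zero, and $\phi_i$
vanishes on the fibers of $\pi$.
\end{proof}

\section{Compact families of abelian varieties}\label{sec:compact}

Let $V$ be of Hilbert--Siegel type and of rank $2g$. Its period map takes values
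in a Shimura variety $S$ with group $G$, uniformized by $D=\prod_\fs\HH_p$. The
compact dual is the product of the Lagrangian Grassmannians of the $V_\fs$.
Because the monodromy is Zariski dense in $G$, the period image lies in no proper
weakly special subvariety, and it contains Hodge generic points of $S$. Because
$G$ is $\Q$-simple, the only weakly special subvarieties through such a point are
the point itself and $S$.

For $S=\cA_g$, the next lemma is a theorem of Grushevsky, Mondello, Salvati
Manni, and Tsimerman \cite{GMST}, who also treat other Shimura varieties. We give
a proof with Chern forms, using Ax--Schanuel in the manner of Andr\'e, Corvaja,
and Zannier \cite{ACZ}.

\begin{lemma}\label{lem:compact}
If the base of $V$ is projective, the period image has dimension less than $g$.
\end{lemma}

\begin{proof}
Otherwise $S$ contains a compact irreducible subvariety $Y$ of dimension $g$ with
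a smooth Hodge generic point $y$. Lift a neighborhood of $y$ to a submanifold
$\tilde Y\subseteq D$, and choose $a\in F_y$ with nonzero component in each
$F_\fs$. The Lagrangian subspaces containing $a$ form a subvariety
$Z\subseteq\check D$ of codimension $g$. By Theorem~\ref{thm:AS}, $y$ is an
isolated point of $\tilde Y\cap Z$. Thus the natural map from the total space of
$F|_{\tilde Y}$ to $V_\C$ has a fiber with an isolated point. Both spaces have
dimension $2g$, so the map is a local isomorphism at some point $(y',a')$. This
means that $\xi\mapsto\theta(\xi)a'$ is an isomorphism $T_{y'}Y\to F_{y'}^\vee$.

In a unitary frame, $\theta$ is a symmetric matrix of $(1,0)$-forms. By
Griffiths' curvature formula, the top Chern form of $F$ is
\[
  \det\Bigl(\frac{\sqrt{-1}}{2\pi}\sum_k\theta_{ik}\wedge\bar\theta_{jk}\Bigr)_{i,j}
  =\int_{\C^g}\prod_{i=1}^g\frac{\sqrt{-1}}{2\pi}
  (\theta a)_i\wedge\overline{(\theta a)_i}\;d\mu(a),
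\]
where $\mu$ is the standard Gaussian measure. (Expand the right-hand side by
Wick's formula; the signs of the determinant come from reordering the
$1$-forms.) This form is semipositive on $Y$ and positive at $y'$, so
$\int_Yc_g(F)>0$. This is impossible, because $c_g(F)$ is zero in
$H^{2g}(\cA_g,\Q)$ \cite{vdG}.
\end{proof}

We will apply this to leaves of foliations that need not be algebraic. The
following statement covers that situation.

\begin{prop}\label{prop:leaf}
Let $\Lambda\subseteq\HH_h$ be a connected locally closed complex submanifold
whose image in $\cA_h$ lies in a compact algebraic subvariety. Suppose that there
is a subspace $K\subseteq\C^h$ such that
\begin{enumerate}
\item for each $a\in K$, the vector $\tau a$ is independent of $\tau\in\Lambda$;
\item each tangent space of $\Lambda$ is the space of contractions of a cubic on
$\C^h$ with kernel $K$.
\end{enumerate}
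Then $\Lambda$ is a point.
\end{prop}

\begin{proof}
Suppose not. Let $Y$ be a resolution of the Zariski closure of the image of
$\Lambda$, and let $V$ be the induced variation on $Y$. We are free to replace
$Y$ by a finite \'etale cover and to shrink $\Lambda$, so we may regard $\Lambda$
as a Zariski dense submanifold of $Y$. By (1), the map $a\mapsto\sum a_ie_i$
identifies $K$ with a fixed subspace of $V_\C$ that lies in $F$ along $\Lambda$.

By Lemma~\ref{lem:prolongation}, each cubic in (2) is a sum $\sum C_\fs$. The
kernel of $C_\fs$ on $F_\fs$ is $K\cap V_\fs$. Let $d_\fs$ be its codimension,
which is also the dimension of the space of contractions of $C_\fs$. Choose a
symplectic factor $H$ for which some $d_\fs$ is positive, and let $\fs$ run over
the ideals of $H$. We may assume that $V_H$ is of Hilbert--Siegel type. Let $Y_H$
be its period image.

The period map of $V_H$ has constant rank $\sum d_\fs$ on $\Lambda$. After
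shrinking, the image of $\Lambda$ in $D$ is a submanifold of that dimension, with
Zariski dense image in $Y_H$. It lies in the variety of tuples of Lagrangian
subspaces containing the $K\cap V_\fs$, which has dimension
$\sum\binom{d_\fs+1}{2}$. Since $d_\fs\leq p$, Theorem~\ref{thm:AS} gives
\[
  \dim Y_H\geq\sum_\fs\left(d_\fs+\binom{p+1}{2}-\binom{d_\fs+1}{2}\right)
  \geq\sum_\fs p=\tfrac12\rk V_H.
\]
This contradicts Lemma~\ref{lem:compact}.
\end{proof}

\section{Degeneration along a boundary stratum}\label{sec:boundary}

In this section and the next, $(V,\phi)$ is a special variation of
Hilbert--Siegel type and of rank $2g$ on $B$. Our aim is to construct a limit of
the identities \eqref{eq:cubic} at the boundary.

Fix a toroidal compactification $\bar\cA_g$ that is good in our sense. We recall
its structure from \cite[Ch.~IV]{FC}. To a locally closed boundary stratum $\cS$
there corresponds a splitting $g=r+h$ with $r\geq1$, and we write
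\[
  \tau=\begin{pmatrix}\tau''&\nu\\ \nu^t&\tau'\end{pmatrix},
  \qquad \tau'\in\HH_h,\quad \nu\in\C^{r\times h}.
\]
Near a point of $\cS$, coordinates are given by the entries of $\tau'$ and $\nu$
and by functions $\exp(2\pi i\chi(\tau''))$, where $\chi$ runs over a basis of
rational linear forms. The boundary divisors are the zero loci of some of the
latter functions, and $e_1,\dots,e_g$ is a frame of $\bar F$.

The stratum $\cS$ is a torsor under an algebraic torus over an abelian scheme
$\cX\to\cA_h$, which has local coordinates $(\tau',\nu)$. The bundle $\bar F|_\cS$
comes from $\cX$, and $e_{r+1},\dots,e_g$ span the subbundle that comes from
$\cA_h$. Over the fiber $A$ of $\cX$ above $\tau'$, the total space of
$\Sym^2\bar F^\vee$ is the space of pairs $(\nu,\dot\tau)$, with $\dot\tau$ a
symmetric matrix, modulo the transformations
\begin{equation}\label{eq:automorphy}
  (\nu,\dot\tau)\mapsto(\nu+\lambda\tau'+\mu,\;L\dot\tau L^t),\qquad
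  L=\begin{pmatrix}1&\lambda\\0&1\end{pmatrix},\quad
  \lambda,\mu\in3\Z^{r\times h}.
\end{equation}

Choose a good compactification $\bar B$ on which the period map extends to a
morphism $\Phi\colon\bar B\to\bar\cA_g$.

\begin{lemma}\label{lem:stratum}
There are boundary divisors $E_1,\dots,E_k$ of $\bar B$, with $k\geq1$, and a
component $Y$ of their intersection, such that
\begin{enumerate}
\item $\Phi(Y)$ lies in a single boundary stratum $\cS$;
\item the induced map $Y\to\cX$ is generically finite onto its image;
\item the monodromy logarithms around $E_1,\dots,E_k$, taken near a point of $Y$,
are linearly independent.
\end{enumerate}
\end{lemma}

\begin{proof}
Start with $Y_0=\bar B$, on which $\Phi$ is generically finite by
Proposition~\ref{prop:decomposition}. Suppose that $Y_j$ is a component of
$E_1\cap\dots\cap E_j$ on which $\Phi$ is generically finite, and that the $j$
logarithms are independent. If $\Phi(Y_j)$ lies neither in $\cA_g$ nor in a
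single boundary stratum, then some boundary prime divisor $\Delta$ of $\bar\cA_g$
meets $\Phi(Y_j)$ without containing it. The intersection has dimension
$\dim Y_j-1$. Hence $\Phi$ is generically finite on some component $Y_{j+1}$ of
$Y_j\cap E_{j+1}$, where $E_{j+1}$ is a component of $\Phi^{-1}(\Delta)$. By the
description of the coordinates, the order of $\Phi^*\Delta$ along $E_i$ is a
linear function of the monodromy logarithm. It is zero for $i\leq j$ and positive
for $i=j+1$, so the logarithms remain independent.

The process ends with some $Y=Y_k$, and $k\geq1$ by Lemma~\ref{lem:compact}.
Finally, $\cS\to\cX$ is affine, hence finite on the compact variety $\Phi(Y)$.
\end{proof}

At a general point of $Y$, choose algebraic local coordinates $t_1,\dots,t_k$,
$s_1,\dots,s_{g-k}$ with $E_j=\{t_j=0\}$. We regard $s$ as a point of a small
ball $\Omega\subseteq Y$, which we will repeatedly replace by a smaller ball, not
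necessarily with the same center. The period matrix has the form
\[
  \tau=\sum_{j=1}^k\frac{\log t_j}{2\pi i}N_j+\tau_0(t,s),
\]
where $\tau_0$ is holomorphic and the $N_j$ are linearly independent integral
symmetric matrices supported in the upper left $r\times r$ block. For
$\xi\in\C^k$, put $N(\xi)=\sum\xi_jN_j$. The local monodromy group consists of
the matrices $\left(\begin{smallmatrix}1&N(\xi)\\0&1\end{smallmatrix}\right)$
with $\xi\in\Z^k$. On the manifold $M=(\C^*)^k\times\Omega$, we have the
multivalued limit period matrix
\[
  \tau^\sharp=\sum_{j=1}^k\frac{\log t_j}{2\pi i}N_j+\tau_0(0,s).
\]
Its blocks $(\tau',\nu)$ depend only on $s$, and by Lemma~\ref{lem:stratum} we
may assume that they define an immersion of $\Omega$. A tangent vector to $M$
therefore annihilates these two blocks exactly when it is \emph{vertical}, that
is, of the form $\sum\xi_jt_j\,\partial/\partial t_j$. We denote this vector by
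$\xi$.

Since $\phi$ is admissible, the functions $u_i$ in \eqref{eq:u} are holomorphic
in $(t,s)$, including along the boundary. Their Jacobian vanishes only on the
boundary, so the $\partial_i$ have Laurent expansions
\[
  \partial_i=\sum_{w\in\Z^k}t^w\,\partial_{i,w}
\]
with exponents bounded below. Here $\partial_{i,w}$ is a combination of the
$t_j\,\partial/\partial t_j$ and the $\partial/\partial s_j$ with coefficients in
$\mathcal O(\Omega)$. Fix $v\in\R_{>0}^k$ with $\Q$-linearly independent entries,
and call $\langle w,v\rangle$ the \emph{order} of $t^w$. Let $-m$ be the exponent
of smallest order that occurs in any of the $\partial_i$, and define vector
fields on $M$ by
\[
  \delta_i=t^{-m}\partial_{i,-m},\qquad \delta_a=\sum a_i\delta_i .
\]
Some of the $\delta_i$ may be zero, but not all. Taking the terms with exponents
$-2m$ and $-m$ in \eqref{eq:cubic}, we find that
\begin{equation}\label{eq:limit}
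  [\delta_a,\delta_b]=0,\qquad
  \delta_a\tau^\sharp(b,c)\ \text{is symmetric in } a,b,c.
\end{equation}

Let $\cG\subseteq T_M$ be the distribution spanned by the $\delta_i$. The absence
of logarithms in the $u_i$ has the following consequence.

\begin{lemma}\label{lem:vertical}
After shrinking $\Omega$, there is a subspace $\ft\subseteq\C^k$, defined over
$\Q$, such that at each point the vertical vectors in $\cG$ are exactly the
$\xi\in\ft$. Moreover, $\langle m,\xi\rangle\neq0$ for every nonzero $\xi\in\ft$.
In particular, $\dim\ft\leq1$.
\end{lemma}

\begin{proof}
Renumber and shrink so that $\delta_1,\dots,\delta_d$ is a basis of $\cG$ at
every point. Let $R$ be the ring of formal series $\sum c_w(s)t^w$, with
$c_w\in\mathcal O(\Omega)$, that have only finitely many terms of order below any
given bound. It is an integral domain containing the $u_i$ and the coefficients
of the $\partial_i$.

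Besides shrinking $\Omega$, we allow two kinds of coordinate changes. The first
kind consists of holomorphic changes of $s$, monomial changes of $t$, and
multiplication of a $t_j$ by an invertible function of $s$. These respect the
torus action on $M$ and do not affect the assertion. The second kind replaces
$t_j$ by $t_j(1+\epsilon)$, or $s_j$ by $s_j+\epsilon$, where all terms of
$\epsilon\in R$ have positive order. By Taylor's formula and successive
approximation, such a substitution is an automorphism of $R$. It leaves unchanged
the term of lowest order of every function and every vector field.

We claim that, in suitable coordinates, $u_{d+1},\dots,u_g$ involve only
$t_1,\dots,t_p$ and $s_1,\dots,s_q$, where $p+q=g-d$. Suppose by induction that
$u_{j+1},\dots,u_g$ involve only such a set of $g-j$ variables. As the $du_i$ are
independent, some term of $u_j$ involves another variable. Let $c(s)t^w$ be the
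first such term, and let $u'$ be $u_j$ minus the finitely many terms of lower
order.

If $w\notin\Z^p$, a monomial change of $t_{p+1},\dots,t_k$ gives
$t^w=t^{w'}t_{p+1}^e$ with $w'\in\Z^p$ and $e>0$. Shrink $\Omega$ so that $c$ has
no zeros, and replace $t_{p+1}$ by
\[
  (t^{-w'}u')^{1/e}=t_{p+1}\,c^{1/e}(1+\epsilon).
\]
If $w\in\Z^p$, then $c$ depends on one of the remaining variables, say $s_{q+1}$.
Shrink $\Omega$ so that $c$ can serve as a coordinate in its place, and replace
$s_{q+1}$ by $t^{-w}u'=c+\epsilon$. In both cases, $u_j$ now involves only one
new variable. This proves the claim.

The vector fields $\partial_1,\dots,\partial_d$ annihilate $u_{d+1},\dots,u_g$,
whose Jacobian with respect to $t_1,\dots,t_p,s_1,\dots,s_q$ is nonzero. So they
annihilate these $g-d$ variables, and so do $\delta_1,\dots,\delta_d$. Thus $\cG$
is spanned by the remaining $d$ coordinate directions, and we can take
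$\ft=0\oplus\C^{k-p}$.

For $i\leq d$, let $c_i(s)t^w$ be the first term of $u_i$ that involves one of
the remaining variables. For $j\leq d$, the term with exponent $w-m$ in
$\partial_ju_i$ is $\delta_j(c_it^w)$, and this is nonzero for some $j$. But
$(\partial_ju_i)$ is the identity matrix. Hence $w=m$, and
$(\delta_j(c_it^m))_{i,j\leq d}$ is the identity matrix as well. A vector
$\xi\in\ft$ with $\langle m,\xi\rangle=0$ annihilates every $c_it^m$, and is
therefore zero.
\end{proof}

\section{Constructing a transvection}\label{sec:transvection}

We keep the notation of the previous section, and prove the central result of
the paper.

\begin{prop}\label{prop:transvection}
There is a vector $\xi\in\Z^k$ such that $N(\xi)$ has rank one.
\end{prop}

The point is to show that all the $\delta_a$ are vertical. In this section we
write $\tau$ for $\tau^\sharp$, and $\tau'',\nu,\tau'$ for its blocks. By
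\eqref{eq:limit}, the tensors
\[
  C_j(a_1,\dots,a_j)=\delta_{a_1}\cdots\delta_{a_{j-2}}\tau(a_{j-1},a_j),
  \qquad j\geq3,
\]
are totally symmetric. Put $F'=0\oplus\C^h\subseteq\C^g$, and let
\[
  K=\{a\in F' : C_3(a,F',F')=0\}=\{a\in F' : \delta_a\tau'=0\}.
\]
This subspace depends only on $s$, and after shrinking $\Omega$ it forms a
subbundle of $M\times F'$. We show that $\delta_a=0$, first for $a\in K$ and then
for $a\in F'$. We start by computing the flow of $\delta_a$.

\begin{lemma}\label{lem:flow}
Let $P\in M$ and $a\in K_P$, and let $\gamma(x)$ be the local integral curve of
$\delta_a$ through $P$. Then $a\in K_{\gamma(x)}$ for all $x$. Along $\gamma$,
the block $\tau'$ is constant, $\nu$ is a polynomial in $x$ of degree at most
one, and $\tau''$ is a polynomial of degree at most two.
\end{lemma}

\begin{proof}
Let $\kappa$ be a local section of $K$, and let $b,c\in F'$ and $e\in\C^g$.
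Differentiating $C_3(\kappa,b,c)=0$ gives
\begin{equation}\label{eq:derivative}
  C_4(\kappa,b,c,e)+C_3(\delta_e\kappa,b,c)=0,
\end{equation}
where $\delta_e\kappa\in F'$. Taking $b\in K$, we obtain
\begin{equation}\label{eq:C4}
  C_4(K,K,F',\C^g)=0.
\end{equation}
Taking $e\in K$ in \eqref{eq:derivative} now shows that $\delta_e\kappa\in K$.
Thus the vector field $(P,a)\mapsto(\delta_a(P),0)$ on $M\times F'$ is tangent to
the total space of $K$, which is the first assertion. Along $\gamma$ we then have
$\delta_a\tau'=0$, and $\delta_a^2\nu=0$ by \eqref{eq:C4}. Finally,
differentiating $C_4(\kappa,\kappa,\kappa,e)=0$ gives
\[
  C_5(\kappa,\kappa,\kappa,e,e')=-3C_4(\kappa,\kappa,\delta_{e'}\kappa,e)=0
\]
for all $e,e'\in\C^g$, so that $\delta_a^3\tau=0$ along $\gamma$.
\end{proof}

\begin{lemma}\label{lem:K}
If $a\in K_P$, then $\delta_a(P)=0$.
\end{lemma}

\begin{proof}
Suppose first that $\delta_a\nu=0$ at $P$. Then $\delta_a(P)$ is vertical, so on
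the torus orbit through $P$ we have $\delta_a=t^{-m}\xi$ for some $\xi\in\ft$. On
this orbit,
\[
  2\pi i\,\delta_a^3\tau=2\langle m,\xi\rangle^2\,t^{-3m}N(\xi).
\]
The left-hand side vanishes by Lemma~\ref{lem:flow}. By Lemma~\ref{lem:vertical}
and the independence of the $N_j$, we get $\xi=0$, as required. It follows that,
for every $s$, a matrix in the space
\[
  \cW_s=\{C_3(a,-,-) : a\in K_s\}
\]
is determined by its off-diagonal block.

It remains to rule out the possibility that $\nu_1=\delta_a\nu(P)$ is nonzero.
Here we use that $\cW$ is algebraic. By GAGA, $\phi^{-1}$ is a rational section
of $\bar F^\vee\otimes T_{\bar B}(-\log(\bar B\setminus B))$. In algebraic frames,
the coefficients of its expansion in $t$ are rational functions on $Y$. A
holomorphic change of frame acts on the term of lowest order through its
restriction to $Y$. Composing with the logarithmic extension of $\theta$, we see
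that $t^mC_3$ is the restriction to $\Omega$ of a rational section of
$\Sym^3\bar F^\vee|_Y$. Consequently $\cW$ is an algebraic subbundle of
$\Sym^2\bar F^\vee$ over a dense Zariski open subset $Y^\circ\subseteq Y$. We may
assume that $Y^\circ\to\cX$ is quasi-finite, and that over all of $Y^\circ$ an
element of $\cW$ is determined by its off-diagonal block. By continuity, it is
enough to treat points $P$ that lie over $Y^\circ$.

Let $A$ be the fiber of $\cX$ above $\tau'(P)$. In the total space of
$\Sym^2\bar F^\vee|_A$, the equations $\dot\tau'=0$ and $\dot\nu=\nu_1$ are
invariant under \eqref{eq:automorphy}. They define an affine subbundle
$\tilde A$, which is algebraic by GAGA. On $\tilde A$, the transformation
\eqref{eq:automorphy} adds $\lambda\nu_1^t+\nu_1\lambda^t$ to $\dot\tau''$. Hence
\[
  \psi(\nu,\dot\tau)=
  \tr\bigl(\dot\tau''-2(\Imag\nu)(\Imag\tau')^{-1}\nu_1^t\bigr)
\]
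is a well-defined continuous function on $\tilde A$. Let
$\Sigma\subseteq\tilde A$ be the intersection of $\tilde A$ with the image of
$\cW$. It is constructible and has finite fibers over $A$.

By Lemma~\ref{lem:flow}, the pair $(\nu,\delta_a\tau)$ is an affine function of
$x$ along $\gamma$. It therefore extends to an entire curve
$\eta\colon\C\to\tilde A$, lying over the linear flow $\nu(x)=\nu(P)+x\nu_1$ on
$A$, and $\eta(x)\in\Sigma$ for small $x$. The function $\psi\circ\eta$ is real
affine, and it is not constant, since
\[
  \frac{\partial(\psi\circ\eta)}{\partial\bar x}
  =-i\,\tr\bigl(\bar\nu_1(\Imag\tau')^{-1}\nu_1^t\bigr)\neq0.
\]

Let $Z$ be the Zariski closure of $\eta(\C)$. It is irreducible and
$Z\cap\Sigma$ is dense in it. Thus $Z$ is finite over a dense Zariski open subset
$U$ of the closure of its image in $A$. Choose $x_0$ with $\nu(x_0)\in U$, and a
real ray from $x_0$ on which $\psi\circ\eta$ is not constant. Linear flows on a
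compact torus are recurrent, so there are points $x_n\to\infty$ on this ray with
$\nu(x_n)\to\nu(x_0)$ in $A$. Because $Z$ is proper over $U$, the points
$\eta(x_n)$ stay in a compact set. But $\psi(\eta(x_n))$ is unbounded, a
contradiction.
\end{proof}

The next step is where the compactness of $Y$ excludes motion of the abelian
part.

\begin{lemma}\label{lem:abelian}
We have $\delta_a=0$ for every $a\in F'$.
\end{lemma}

\begin{proof}
The commuting vector fields $\delta_a$ with $a\in F'$ define a local action of
$F'$ on $M$. By Lemma~\ref{lem:K}, the infinitesimal stabilizer of $P$ is exactly
$K_P$. As the group is commutative, $K$ is constant along the local orbit of $P$.
By the definition of $K$, the map $\tau'$ embeds a small piece of this orbit as a
submanifold $\Lambda\subseteq\HH_h$ of dimension $h-\dim K$. Its tangent spaces
are the spaces of contractions of the cubics $C_3|_{F'}$, which have kernel $K$.
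For $a\in K$ and $b,c\in F'$ we have $\delta_b\tau'(a,c)=C_3(a,b,c)=0$, so
$\tau'a$ is constant on $\Lambda$. Finally, the image of $\Lambda$ in $\cA_h$
lies in the image of the compact variety $Y$. By Proposition~\ref{prop:leaf},
$\Lambda$ is a point, and so $K=F'$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:transvection}]
By Lemma~\ref{lem:abelian} and the symmetry of $C_3$, we have
$\delta_e\tau(a,-)=0$ for all $e\in\C^g$ and $a\in F'$. Thus every $\delta_e$
annihilates $\tau'$ and $\nu$, and is vertical. Since $\cG\neq0$,
Lemma~\ref{lem:vertical} shows that $\cG$ is spanned by a single nonzero vector
$\xi\in\Z^k$. At a point of $M$ we therefore have
\[
  C_3(e,-,-)=\ell(e)N(\xi)
\]
for a nonzero linear form $\ell$. By symmetry, $\ker\ell$ lies in the kernel of
$N(\xi)$. As $N(\xi)\neq0$, it has rank one.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

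To apply Theorem~\ref{thm:SV}, we still need a second transvection. It comes from
the stabilizer of the direction of the first.

\begin{lemma}\label{lem:second}
Let $\Gamma\subseteq\Sp_{2g}(\Z)$ be Zariski dense and contain a transvection $T$
with direction $a$. Suppose that some $\gamma\in\Gamma$ fixes $a$ and has infinite
order on $\Q^{2g}/\Q a$. Then $\Gamma$ has finite index.
\end{lemma}

\begin{proof}
Write $T(x)=x+n\langle x,a\rangle a$ with $a$ primitive and $n\in\Z$. The proper
subspaces $U_e=\{x : \gamma^ex-x\in\Q a\}$, for $e\geq1$, increase under
divisibility, so they all lie in one proper subspace $U$. The orbit $\Gamma a$ is
Zariski dense, and thus contains a vector $c\notin U\cup a^\perp$. Put
$q=n\langle c,a\rangle^2$, and choose $e\geq1$ with $\gamma^e\equiv1\pmod q$.
Then $\langle\gamma^ec,c\rangle=jq$ for an integer $j$. The vector
\[
  b=T^j\gamma^ec=\gamma^ec+jn\langle c,a\rangle a
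\]
satisfies $\langle b,c\rangle=jq-jq=0$. We have $b\neq c$ because $c\notin U$,
while $\langle b,a\rangle=\langle c,a\rangle\neq0$. Hence $b$ and $c$ are linearly
independent. Both lie in $\Gamma a$, so they are directions of conjugates of $T$,
and Theorem~\ref{thm:SV} applies.
\end{proof}

\begin{prop}\label{prop:simple}
The monodromy group $\Gamma$ of a special variation of Hilbert--Siegel type and
of rank $2g$ has finite index in $\Sp_{2g}(\Z)$.
\end{prop}

\begin{proof}
If $g=1$, the period map is a dominant morphism of curves, and the image of the
fundamental group has finite index. Let $g\geq2$. By
Proposition~\ref{prop:transvection}, the local monodromy group at $Y$ contains a
transvection $T$, say with direction $a$. The rational operator $\log T\in\fg$
has rank one, so it lies in a single ideal $\mathfrak{sp}(V_\fs)$. This ideal is
then Galois invariant. Since $G$ is $\Q$-simple, $G=\Sp_{2g}$.

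It remains to find $\gamma$ as in Lemma~\ref{lem:second}. If $k\geq2$, take the
monodromy around a divisor $E_j$ with $N_j\notin\Q N(\xi)$. It fixes $a$, and the
image of its logarithm is not contained in $\Q a$.

If $k=1$, then $N_1$ has rank one. It also lies in the relative interior of the
cone defining $\cS$, so $r=1$. Thus $\cX=\Pi\backslash(\C^{g-1}\times\HH_{g-1})$,
where $\Pi$ is the torsion-free group induced on $\Z^{2g}/\Z a$ by the stabilizer
of the primitive vector $a$ in the level $3$ subgroup. The map $Y\to\cX$ is not
constant, since $\dim Y=g-1\geq1$. As $Y$ is compact, the map does not lift to
$\C^{g-1}\times\HH_{g-1}$, so some loop in $Y$ has nontrivial image in $\Pi$. Move
this loop off the other boundary divisors, and push it into $B$ inside a tubular
neighborhood of $Y$. Its monodromy $\gamma$ fixes $a$ and induces the given
element of $\Pi$, which has infinite order.
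\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $2g$ be the rank of $V$; we may assume that $g\geq1$. Replacing $B$ by a
general complete intersection of dimension $g$, and then by a dense Zariski open
subset, does not change $\Gamma$. By Lemma~\ref{lem:admissible}, we may therefore
assume that $(V,\phi)$ is a special variation. After a finite \'etale cover, it
decomposes as in Proposition~\ref{prop:decomposition}, and $\Gamma$ preserves each
$V_i$ and acts trivially on $V_0$.

Fix $i\geq1$ and a very general point $b\in B$. Consider the fiber through $b$ of
the product of the period maps of the $V_j$ with $j\neq0,i$. Its tangent space at
$b$ is $\bigcap_{j\neq0,i}\ker\phi_j$, on which $\phi_i$ is surjective. So the
fiber contains a smooth connected locally closed subvariety $B_i$ through $b$ on
which $\phi_i$ is an isomorphism. The monodromy group $\Gamma_i\subseteq\Gamma$
of $B_i$ acts trivially on every $V_j$ with $j\neq i$, and hence lies in $G_i$.

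The period map of $V_i$ on $B_i$ is an immersion at $b$, so $\Gamma_i$ is
infinite. The identity component of its Zariski closure is normal in the
Mumford--Tate group at $b$, which contains $G_i$. It therefore equals $G_i$. Thus
$(V_i,\phi_i)$ restricts to a special variation of Hilbert--Siegel type on $B_i$.
By Proposition~\ref{prop:simple}, $\Gamma_i$ has finite index in $\Sp(V_{i,\Z})$.
The theorem now follows from the inclusions
\[
  \Gamma_1\times\dots\times\Gamma_l\subseteq\Gamma\subseteq
  \Sp(V_{1,\Z})\times\dots\times\Sp(V_{l,\Z}).
\]
The subspaces $V_i$ are determined by $G$, so they are Hodge substructures at
every point of the original base.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:HK}]
The smooth fibers are abelian varieties, and the image of
$H^2(X,\Q)\to H^2(X_b,\Q)$ is spanned by an ample class \cite{HM}. Hence $V$ is
polarizable even if $X$ is not projective, and Theorem~\ref{main} applies. The
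group $\Gamma$ normalizes $G$, so it preserves $V_0$ and permutes
$V_1,\dots,V_l$. The sum over each orbit is a subvariation. By Voisin's
irreducibility theorem \cite{Voisin:torsion}, either $V_\Q=V_0$, or $V_0=0$ and
the $V_i$ form a single orbit. In the second case they all have the same
dimension, and $l=1$ if some smooth fiber is simple.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:families}]
Let $X$ be a smooth projective model of the total space of the family. The
symplectic form pulls back to a holomorphic $2$-form on $X$ that vanishes on the
smooth fibers. In (1), $\phi$ is an isomorphism by nondegeneracy. In (2),
deformations of a Lagrangian submanifold $L$ are unobstructed and remain
Lagrangian \cite{Voisin:stability}, and $\phi$ is the isomorphism
$H^0(L,N_L)\cong H^0(L,\Omega^1_L)$. In (3), a nonzero tangent vector at a
general point of the base gives a normal vector field that is nonzero at the
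general point of the curve. So $\phi$ is injective, and both sides have
dimension~$g$.
\end{proof}

\begin{remark}
The index in Theorem~\ref{main} cannot be bounded. The hypothesis is preserved by
finite covers of the base, so together with $\Gamma$, every subgroup of finite
index occurs.
\end{remark}

\begin{remark}
The extension of $\sigma$ to a compact total space enters twice, in
Proposition~\ref{prop:decomposition}(2) and in the construction of
Section~\ref{sec:boundary}. The theorem makes no assertion about integrable
systems whose symplectic form has poles at infinity, such as Hitchin systems.
\end{remark}

\begin{thebibliography}{GMST24}

\bibitem[And92]{Andre}
Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem
of the fixed part}, Compositio Math. \textbf{82} (1992), 1--24.

\bibitem[ACZ20]{ACZ}
Y.~Andr\'e, P.~Corvaja, and U.~Zannier, \emph{The Betti map associated to a
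section of an abelian scheme}, Invent. Math. \textbf{222} (2020), 161--202.

\bibitem[BDN22]{BDN}
J.~Bajpai, D.~Dona, and M.~Nitsche, \emph{Arithmetic monodromy in $\Sp(2n)$},
arXiv:2209.07402.

\bibitem[Bak25]{Bakker}
B.~Bakker, \emph{A short proof of a conjecture of Matsushita}, Adv. Math. (2025).

\bibitem[BS23]{BS}
B.~Bakker and Ch.~Schnell, \emph{A Hodge-theoretic proof of Hwang's theorem on
base manifolds of Lagrangian fibrations}, arXiv preprint, 2023.

\bibitem[Del74]{Deligne}
P.~Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES \textbf{43}
(1974), 273--307.

\bibitem[DM86]{DeligneMostow}
P.~Deligne and G.~D. Mostow, \emph{Monodromy of hypergeometric functions and
non-lattice integral monodromy}, Publ. Math. IH\'ES \textbf{63} (1986), 5--89.

\bibitem[DM96]{DM}
R.~Donagi and E.~Markman, \emph{Spectral covers, algebraically completely
integrable Hamiltonian systems, and moduli of bundles}, Lecture Notes in Math.
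1620, Springer, 1996, 1--119.

\bibitem[FC90]{FC}
G.~Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer,
1990.

\bibitem[Fre99]{Freed}
D.~Freed, \emph{Special K\"ahler manifolds}, Comm. Math. Phys. \textbf{203}
(1999), 31--52.

\bibitem[vdG99]{vdG}
G.~van der Geer, \emph{Cycles on the moduli space of abelian varieties}, Moduli
of curves and abelian varieties, Vieweg, 1999, 65--89.

\bibitem[GS75]{GS}
P.~Griffiths and W.~Schmid, \emph{Recent developments in Hodge theory: a
discussion of techniques and results}, Discrete subgroups of Lie groups and
applications to moduli, Oxford Univ. Press, 1975, 31--127.

\bibitem[GMST24]{GMST}
S.~Grushevsky, G.~Mondello, R.~Salvati Manni, and J.~Tsimerman, \emph{Compact
subvarieties of the moduli space of complex abelian varieties}, arXiv:2404.06009.

\bibitem[HM22]{HM}
D.~Huybrechts and M.~Mauri, \emph{Lagrangian fibrations}, Milan J. Math.
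\textbf{90} (2022), 459--483.

\bibitem[Jan83]{Janssen}
W.~A.~M. Janssen, \emph{Skew-symmetric vanishing lattices and their monodromy
groups}, Math. Ann. \textbf{266} (1983), 115--133.

\bibitem[MPT19]{MPT}
N.~Mok, J.~Pila, and J.~Tsimerman, \emph{Ax--Schanuel for Shimura varieties},
Ann. of Math. \textbf{189} (2019), 945--978.

\bibitem[MS21]{MS}
G.~Mondello and R.~Salvati Manni, \emph{Universally irreducible subvarieties of
Siegel moduli spaces}, arXiv:2105.03861.

\bibitem[Nor86]{Nori}
M.~V. Nori, \emph{A nonarithmetic monodromy group}, C. R. Acad. Sci. Paris
S\'er. I Math. \textbf{302} (1986), 71--72.

\bibitem[Sar14]{Sarnak}
P.~Sarnak, \emph{Notes on thin matrix groups}, Thin groups and superstrong
approximation, Cambridge Univ. Press, 2014, 343--362.

\bibitem[SV14]{SV}
S.~Singh and T.~N. Venkataramana, \emph{Arithmeticity of certain symplectic
hypergeometric groups}, Duke Math. J. \textbf{163} (2014), 591--617.

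\bibitem[Var25]{Varvak1}
E.~Varvak, \emph{The monodromy of compact Lagrangian fibrations},
arXiv:2504.21740.

\bibitem[Var26]{Varvak2}
E.~Varvak, \emph{The Mumford--Tate group of a very general Lagrangian fiber},
arXiv:2610.02481.

\bibitem[Voi92]{Voisin:stability}
C.~Voisin, \emph{Sur la stabilit\'e des sous-vari\'et\'es lagrangiennes des
vari\'et\'es symplectiques holomorphes}, Complex projective geometry, London
Math. Soc. Lecture Note Ser. 179, 1992, 294--303.

\bibitem[Voi18]{Voisin:torsion}
C.~Voisin, \emph{Torsion points of sections of Lagrangian torus fibrations and
the Chow ring of hyper-K\"ahler manifolds}, Geometry of moduli, Abel Symp. 14,
Springer, 2018, 295--326.

\end{thebibliography}

\end{document}
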